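\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}

\begin{document}

\title[Thin spectral clusters on polygonal domains]{$L^p$-bounds on thin spectral clusters associated to polygonal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the optimal $L^2\to L^q$ bound, $q>6$, for spectral windows of polynomially small width on every polygon, and more generally on every compact Euclidean surface with conic singularities. In particular, normalized eigenfunctions are $O(\lambda^{1/2-c})$ for an absolute constant $c>0$. No rationality, convexity or Diophantine hypothesis is made. The geometric input is a polynomial bound on the number of directions leading to a cone point, counted at a finite angular resolution. For $2<q\le6$ we show that Sogge's bounds are never saturated by the eigenfunctions of a polygon, and that they improve by a power for rational polygons with algebraic vertices.
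\end{abstract}

\maketitle

\section{Introduction}

Consider a compact, connected polygonal domain $\Omega\subset\RR^2$ with arbitrary angles and side lengths, and let $\Delta\ge0$ be its Dirichlet or Neumann Laplacian. Choose an orthonormal eigenbasis, $\Delta\phi_j=\lambda_j^2\phi_j$, and for $\lambda\ge0$ and $0<\veps\le1$ set
\[
\Pi_{\lambda,\veps}f=\sum_{\lambda_j\in[\lambda,\lambda+\veps)}\langle f,\phi_j\rangle\phi_j .
\]
Blair, Ford and Marzuola \cite{BFM} proved that unit windows obey the bounds found by Sogge \cite{So88} on closed surfaces:
\begin{equation}\label{unit}
\|\Pi_{\lambda,1}\|_{L^2\to L^q}\le C(1+\lambda)^{\delta(q)},\qquad
\delta(q)=\begin{cases}\frac14-\frac1{2q},&2\le q\le6,\\[2pt] \frac12-\frac2q,&6\le q\le\infty.\end{cases}
\end{equation}
These are sharp. To do better for eigenfunctions we pass to thin clusters, $\veps\ll1$, which see the global geometry.

On smooth manifolds of nonpositive curvature one can take $\veps=1/\log\lambda$ and gain a power of $\log\lambda$. This goes back to B\'erard \cite{Be} and was developed in \cite{HT,BS,HS}; see \cite{Zh} for sharp results without conjugate points. Windows of polynomially small width have mostly been reached in the presence of symmetry, as on tori \cite{GM} or on the disk and surfaces of revolution \cite{Ch}. We know of no improvement of \eqref{unit} for polygons, apart from those whose eigenfunctions lift to a torus. Our main result is a power improvement for all of them.

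\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa>0$ such that for any polygonal domain $\Omega$ and $6<q\le\infty$,
\begin{equation}\label{main}
\|\Pi_{\lambda,\veps}f\|_{L^q}\le C\veps^{1/2}\lambda^{\delta(q)}\|f\|_{L^2},\qquad \lambda\ge1,\quad \lambda^{-\kappa(1-\frac6q)}\le\veps\le1,
\end{equation}
where $C$ depends only on $\Omega$ and $q$. Consequently, an $L^2$ normalized eigenfunction with eigenvalue $\lambda^2\ge1$ satisfies
\[
\|\phi_\lambda\|_{L^q}\le C\lambda^{\delta(q)-\frac\kappa2(1-\frac6q)},
\]
and the multiplicity of $\lambda^2$ is $O(\lambda^{1-\kappa})$.
\end{theorem}

The factor $\veps^{1/2}$ is optimal on every polygon. Indeed, \eqref{unit} is sharp, and $\|\Pi_{\lambda,1}\|_{2\to q}^2\le\sum_{0\le j\le1/\veps}\|\Pi_{\lambda+j\veps,\veps}\|_{2\to q}^2$. For the remaining exponents we have the following. As usual, $\Omega$ is \emph{rational} if the linear parts of the reflections in its sides generate a finite group.

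\begin{theorem}\label{thm:low}
Let $\Omega$ be any polygonal domain and $2<q\le6$. If $\veps(\lambda)\to0$ as $\lambda\to\infty$, then
\begin{equation}\label{littleo}
\|\Pi_{\lambda,\veps(\lambda)}\|_{L^2\to L^q}=o(\lambda^{\delta(q)}).
\end{equation}
If $\Omega$ is rational and its vertices have algebraic coordinates, then for some $c=c(\Omega,q)>0$,
\begin{equation}\label{lowpower}
\|\Pi_{\lambda,\veps}\|_{L^2\to L^q}\le C(\veps+\lambda^{-1})^{c}\lambda^{\delta(q)},\qquad\lambda\ge1,\quad 0<\veps\le1.
\end{equation}
\end{theorem}

\begin{remark}
Up to similarity, \eqref{lowpower} applies to every regular polygon and every rational triangle, so these enjoy a power saving for all $q>2$. We do not know whether \eqref{lowpower} holds for every polygon. The constants $\kappa$ and $c$ are small, and we do not claim that they are optimal.
\end{remark}

Following \cite{BFM}, we work on a compact Euclidean surface with conic singularities (ESCS). This is a surface $X$ locally isometric to the plane or to a flat cone of total angle $2\pi\rho$, and $\Delta$ denotes the Friedrichs Laplacian. We take $X$ connected and oriented, and write $\Sigma$ for its set of cone points. Angle $2\pi$ is allowed, so we may assume $\Sigma\neq\emptyset$. The double of $\Omega$ is an ESCS, on which Dirichlet and Neumann eigenfunctions extend to odd and even eigenfunctions. The bound \eqref{unit} holds on every compact ESCS \cite[Theorem 2]{BFM}.

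A \emph{saddle connection} is a geodesic segment which meets $\Sigma$ exactly at its endpoints. Let $\zeta(L)$ be the least nonzero value of $|\sin\varphi|$, where $\varphi$ is an angle between two saddle connections of length at most $L$ issuing from the same point. All determinations of the angle with $|\varphi|\le2\pi$ are counted, and $\zeta(L)=1$ if there is no such value. Theorems \ref{thm:main} and \ref{thm:low} are consequences of the next statement, together with a verification of \eqref{dioph} in \S\ref{sec:end}.

\begin{theorem}\label{thm:X}
On any compact ESCS, \eqref{main} holds for $6<q\le\infty$ and \eqref{littleo} holds for $2<q\le6$. Moreover \eqref{lowpower} holds for $2<q\le 6$ provided that, for some constant $C$,
\begin{equation}\label{dioph}
\zeta(L)\ge L^{-C},\qquad L\ge2 .
\end{equation}
\end{theorem}

\subsection{Obtaining estimates on thin clusters}\label{sec:prelim}

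A window of width $\veps$ involves waves travelling for time $1/\veps$. The obstacle is that a wave front is cut each time it passes a cone point. For $p\in X$, let $B_p(L)$ be the set of directions at $p$ in which a geodesic reaches $\Sigma$ at some time in $(0,L]$. For vertices of rational polygons its size grows quadratically \cite{Ma}. For general polygons Katok \cite{Ka} proved subexponential growth and conjectured polynomial growth. Scheglov \cite{Sc} obtained the bound $\exp(L^{o(1)})$ for almost every triangle, and \cite{KNT} contains polynomial bounds along subsequences and for the metric complexity. We do not prove Katok's conjecture. However, a wave cannot distinguish directions which are very close, and the following substitute suffices.

\begin{theorem}\label{thm:count}
For each $0<\gamma<1$ there is an exponent $a=a(\gamma)$, independent of $X$, such that for all $p\in X$, $L\ge2$ and $0<\vartheta\le1$, the set $B_p(L)$ is covered by $C_{X,\gamma}L^a\vartheta^{-\gamma}$ arcs of length $\vartheta$. In addition,
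\begin{equation}\label{quasi}
M(L):=1+\sup_p\#B_p(L)\le\exp(C_X\log^2L).
\end{equation}
\end{theorem}

For $q>6$ we build a parametrix for the resolvent by deleting these arcs from a Green function. Separating good and bad directions is in the spirit of \cite{SZ,CG}, and the final interpolation is that of Hassell and Tacy \cite{HT}. For $q\le6$ we reduce to beams of Gaussian dimensions, as in the Kakeya--Nikodym method \cite{So11}. A beam along a chain of aligned saddle connections is split in half at each cone point; see \cite{FHH} for the diffraction in this regime. We show that such a beam disperses by means of the complex scaling of \cite{AC}.

We now fix notation. Implicit constants may depend on $X$ and $q$, and $\lambda$ is large. After rescaling, each ball of radius $10$ lies in a chart isometric to an open subset of a flat cone, whose tip is the only possible point of $\Sigma$ in the chart. Saddle connections then have length at least $10$. Fix a smooth function $0\le\beta\le1$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$.

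If $\iota:U\to X$ is a local isometry and $F$ has compact support in $U$, put $F^\sharp(y)=\sum_{\iota(x)=y}F(x)$. This operation commutes with $\Delta$, and $\|F^\sharp\|_2\le m^{1/2}\|F\|_2$ if $\iota$ has multiplicity at most $m$ on $\supp F$. A convex planar set of diameter at most $2$ which is mapped into $X\setminus\Sigma$ lies in one chart and subtends an angle at most $\pi$ at the tip, so its multiplicity is bounded. By subdivision,
\begin{equation}\label{mult}
\text{a convex set of diameter $O(L)$, $L\ge1$, has multiplicity $O(L^2)$.}
\end{equation}

Write $P=\sqrt\Delta$, $z=\lambda+i\veps$, $T=1/\veps$ and
\[
R(z)=(\Delta-z^2)^{-1},\quad Q_\veps=\Im R(z)=2\lambda\veps|\Delta-z^2|^{-2},\quad \|f\|_*=\sup_{k\ge0}\|\Pi_{k,1}f\|_2 .
\]
For $\tau\ge0$ we have $|\tau^2-z^2|\approx(\tau+\lambda)(\veps+|\tau-\lambda|)$. Hence
\begin{equation}\label{window}
\|\Pi_{\lambda,\veps}f\|_2^2\lesssim\lambda\veps\langle Q_\veps f,f\rangle .
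\end{equation}
Summing over unit windows and using \eqref{unit}, we also get
\begin{gather}
\|Q_\veps\|_{q'\to q}\lesssim T\lambda^{2\delta(q)-1},\qquad \|R(z)\|_{2\to\infty}\lesssim T\lambda^{-1/2},\label{res1}\\
\|R(z)f\|_2=\|R(\bar z)f\|_2\lesssim T\lambda^{-1}\|f\|_*,\qquad\langle Q_1f,f\rangle\lesssim\lambda^{-1}\|f\|_*^2.\label{res2}
\end{gather}

Finally, we use the Cheeger--Taylor formula \cite{CT}, recalled in \cite[\S1.1]{BFM}, in the following form. On a flat cone, for $t>0$,
\begin{equation}\label{mixture}
\frac{\sin tP}{P}(x,y)=\frac1{2\pi}\int(t^2-D^2)_+^{-1/2}\,dm_{x,y}(D),
\end{equation}
where $m_{x,y}$ is a real measure on $[\dist(x,y),\infty)$, independent of $t$, with total variation at most $C_\rho$. Indeed, the geometric part consists of at most $1+1/\rho$ unit masses. The diffracted part is the image under $D^2=r_x^2+r_y^2+2r_xr_y\cosh s$ of two densities on $s>0$ of the form $-\sin\varphi/[2\pi\rho(\cosh(s/\rho)-\cos\varphi)]$, each of mass at most $\frac12$.

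\section{Geodesics which meet a cone point}

In this section we prove Theorem \ref{thm:count}. Here constants depend on $X$ only when a subscript says so.

\subsection{Words and their widths}

Triangulate $X$ by Euclidean triangles whose vertices include $\Sigma$. Near a vertex a straight segment sweeps out an angle less than $\pi$, so a geodesic of length $t$ is cut into at most $C_X(1+t)$ pieces. Now cut each triangle along a square grid of mesh $\mathfrak m$, and cone off each resulting convex cell from an interior point. A cell has an absolutely bounded number of vertices on its boundary, including those of its neighbors. A geodesic of length $t$ therefore crosses at most $C(t/\mathfrak m+C_X(1+t))$ edges of the new triangulation. Take $\mathfrak m$ small and, in this section only, use it as the unit of length. Then all edges have length at most $2$, and for an absolute constant $c_0>0$,
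\begin{equation}\label{cross}
\text{a geodesic segment which crosses $n$ edges has length at least $c_0n-C_X$.}
\end{equation}

A \emph{word} of length $n$ is a sequence $\be=(e_0,\dots,e_n)$ of co-oriented edges, in which $e_{k+1}$ is one of the two exits from the triangle entered through $e_k$. Unfold these triangles into the plane, and let $U_k$ and $V_k$ be the left and right endpoints of $e_k$. A directed line \emph{threads} $\be$ if all $U_k$ lie strictly to its left and all $V_k$ strictly to its right. The threading lines correspond to the geodesics which cross $e_0,\dots,e_n$ in turn. We call $\be$ \emph{admissible} if there is such a line.

For a direction $\omega$ with left normal $\omega^\perp$, put
\[
\ell_\be(\omega)=\min_{i,j}(U_i-V_j)\cdot\omega^\perp,\qquad\Theta(\be)=\{\ell_\be>0\},\qquad w(\be)=\max_\omega\ell_\be(\omega).
\]
The threading lines of direction $\omega\in\Theta(\be)$ fill a strip of width $\ell_\be(\omega)$. The function $\ell_\be$ is $(2n+2)$-Lipschitz, and $\Theta(\be)$ is an open arc, being an intersection of open half-circles. For admissible words,
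\begin{equation}\label{sep}
|U_i-V_j|\ge c_0|i-j|-C_X,\qquad|U_i-V_j|\ge c_X>0 .
\end{equation}
The first bound follows from \eqref{cross}. The second follows from the first, since there are finitely many words of bounded length. At the midpoint of $\Theta(\be)$ we have $\ell_\be\ge c_X\sin(|\Theta(\be)|/2)$, so
\begin{equation}\label{arc}
|\Theta(\be)|\le C_X\,w(\be).
\end{equation}

\subsection{Counting words}

\begin{lemma}\label{lem:Z}
Let $0<\gamma<1$ and $Z(n)=\sum w(\be)^\gamma$, summed over the admissible words of length $n$. Then $Z(n)\le C_{X,\gamma}n^a$ for $n\ge1$, where $a$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
Let $\be$ be admissible of length $n\ge n_X$, and write $w=w(\be)=\ell_\be(\omega_0)$. We first show that the widest strip is pinned by two vertices which are not too far apart.

The number $w$ is the distance between the convex hulls of $\{U_k\}$ and $\{V_k\}$. Let $t$ be the coordinate along the strip, normalized to vanish at a closest pair of points of the two hulls. Each point of this pair is a convex combination of vertices on the corresponding boundary line of the strip. So the boundary contains vertices $U_{i_1},V_{j_1}$ with $t\le0$, and vertices $U_{i_2},V_{j_2}$ with $t\ge0$. The central line crosses $e_k$ within distance $2$ of $U_k$ and $V_k$. Hence \eqref{cross} gives $\max(i_1,j_1)\le\min(i_2,j_2)+C_X$, and one of the two pairs satisfies
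\begin{equation}\label{pin}
(U_i-V_j)\cdot\omega_0^\perp=w,\qquad|i-j|\le n/2+C_X .
\end{equation}

Let $b$ be the largest power of two not exceeding $\max(1,|i-j|/16)$. Let $I$ be the smallest interval which contains $i$ and $j$ and has its endpoints in $b\mathbb Z\cup\{n\}$. Then $|I|\le\min(34b,2n/3)$, and for each $b$ there are $O(n/b)$ possible intervals $I$. Let $\bff$ be the subword of $\be$ indexed by $I$. Clearly $w(\bff)\ge w$.

We claim that for given $b$, $I$, $\bff$ and $k\in\mathbb Z$, there are at most $Cn/b$ words $\be$ with these data and $2^{-k}<w\le2^{1-k}$. Here $C$ is absolute if $b\ge b_X$, and depends on $X$ otherwise. The constants in the rest of this paragraph follow the same rule. By \eqref{sep}, $|U_i-V_j|\ge cb$. By \eqref{pin}, one of the directions $\pm(U_i-V_j)$ is then within $Cw/b$ of $\omega_0$. This direction is not in $\Theta(\bff)$, while $\omega_0$ is. Thus $\omega_0$ is within $Cw/b$ of an endpoint of $\Theta(\bff)$. Give the space of lines the measure (angle)$\times$(offset). The lines threading $\be$ whose direction is within $w/(4n+4)$ of $\omega_0$ have measure at least $w^2/(4n+4)$. They belong to the set
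\[
\{\text{lines threading $\bff$ whose direction is within $C2^{-k}/b$ of $\partial\Theta(\bff)$}\}.
\]
This set does not depend on $\be$. Its measure is at most $C4^{-k}/b$, since $\ell_\bff$ is $O(b)$-Lipschitz and vanishes on $\partial\Theta(\bff)$. A line threading $\bff$ determines its geodesic, so distinct words $\be$ occupy disjoint parts of the set. The claim follows.

Now sum over $k$ with $2^{-k}\le w(\bff)$, which is a geometric series because $\gamma>0$. Then sum over $\bff$, $I$ and $b$. With $Z^*(m)=\max_{m'\le m}Z(m')$, we obtain
\[
Z(n)\le C_{X,\gamma}n^2+C_\gamma\sum_{b_X\le b\le n}(n/b)^2\,Z^*\big(\min(34b,2n/3)\big),
\]
where $b$ runs over powers of two. For $a\ge3$,
\[
\sum_{b\le n}(n/b)^2\min(34b/n,2/3)^a\le2\cdot34^3(2/3)^{a-3}.
\]
Choose $a$ so that the right side is at most $1/(2C_\gamma)$. The lemma follows by induction on $n$.
\end{proof}

\begin{lemma}\label{lem:quasi}
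The number $N(n)$ of admissible words of length $n\ge2$ is at most $\exp(C_X\log^2n)$.
\end{lemma}

\begin{proof}
We use the polynomial bound on directional complexity from \cite{GT}, whose proof we recall. Fix an edge $e$ and a direction $\omega$ crossing it. Among the parallel rays leaving $e$ in direction $\omega$, the word of length $n$ changes only at rays which meet a vertex within $n$ crossings. Fix a planar chart for each triangle, and let $d$ be the number of edges. The direction of such a ray on arrival is $\omega$ plus an integer combination, with coefficients $O(n)$, of the $d$ rotation angles of the gluing maps. The ray is determined by this direction, the corner at which it arrives, and the number of crossings. So at most $C_Xn^{d+1}$ words of length $n$ begin with $e$ and have $\omega\in\Theta$. The same holds for words ending with $e$.

An admissible word of length $2n$ consists of two words of length $n$ which share an edge and whose arcs $\Theta$ intersect. When two open arcs intersect, one of them contains the directions immediately following the initial endpoint of the other. Hence $N(2n)\le C_Xn^{d+1}N(n)$. Since $N$ is nondecreasing, the lemma follows by iteration.
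\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $F$ be the finite set of directions at $p$ whose ray meets a vertex before it has crossed $n+1$ edges. By \eqref{cross}, $B_p(L)\subset F$ for some $n\le C_XL$. On each arc $J$ of the complement of $F$, the first $n+1$ edges crossed form a fixed admissible word $\be$, and $|J|\le C_Xw(\be)$ by \eqref{arc}. Each word arises from at most three arcs, because $p$ has at most three positions in the triangle preceding $e_0$. So Lemma \ref{lem:quasi} gives \eqref{quasi}. The $\vartheta$-neighborhood of $F$ has measure at most
\[
\sum_J\min(|J|,2\vartheta)\le C_X\vartheta^{1-\gamma}Z(n),
\]
and Lemma \ref{lem:Z} gives the covering bound.
\end{proof}

\section{Thin cluster estimates for $q>6$}

\subsection{Removing the singular directions}

Let $C_p$ be the tangent cone at $p\in X$, with polar coordinates $(r,\omega)$. Let $\cU_p\subset C_p$ consist of the tip and the points whose radial geodesic does not meet $\Sigma$ at times in $(0,r]$. We push functions forward by $\exp_p:\cU_p\to X$. At most one direction meets $\Sigma$ by time $1$, so by \eqref{mult} the multiplicity of $\exp_p$ on $\{r\le1\}$ is bounded.

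\begin{lemma}\label{lem:cut}
Let $\lambda^{-1}\le d\le1$, $L\ge2$, $A\ge1$ and $\vartheta^{-2}+A\vartheta^{-1}\lesssim\lambda d$. Suppose that $B_p(L)$ is covered by $N\ge1$ arcs of length $\vartheta$. Then there is a smooth, compactly supported function $0\le\chi\le1$ on $C_p$, independent of $\veps$, with the following properties. It equals $1$ for $r\le d/2$, the set $\supp\chi\cap\{r>3d/4\}$ lies in $\cU_p$, and $\exp_p$ has multiplicity $O(NL^2)$ on $\cU_p\cap\supp\chi$. Moreover, if
\begin{equation}\label{Whyp}
|W|+\lambda^{-1}|\partial_rW|+A^{-1}|\partial_\omega W|\lesssim(\lambda r)^{-1/2}e^{-\veps r}\mathfrak a(\omega),\qquad r\ge d/2,
\end{equation}
with $0\le\mathfrak a\le1$, then
\begin{equation}\label{comm}
\|[\Delta,\chi]W\|_{L^2(C_p)}\lesssim\lambda^{1/2}\big((N\vartheta/d)^{1/2}+\|\mathfrak a\|_{L^2}\,e^{-\veps L/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose $0\le\chi_0(\omega)\le1$ which vanishes near the $N$ arcs, equals $1$ off a set of measure $O(N\vartheta)$, and satisfies $|\chi_0^{(j)}|\lesssim\vartheta^{-j}$. Put
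\[
\chi=\beta(r/L)\big[\beta(r/d)+(1-\beta(r/d))\chi_0(\omega)\big].
\]
Outside $\{r\le3d/4\}$, its support lies in $O(N)$ convex sectors of radius $L$ contained in $\cU_p$. The multiplicity bound thus follows from \eqref{mult}.

The commutator has three parts. Radial derivatives at $r\approx d$ give a term of size $(\lambda/d)(\lambda d)^{-1/2}$ on a set of area $O(d^2N\vartheta)$. Angular derivatives give a term of size $r^{-2}(\vartheta^{-2}+A\vartheta^{-1})(\lambda r)^{-1/2}$, supported where $r\ge d/2$ and $\chi_0\ne1$. Both have norm $O(\lambda^{1/2}(N\vartheta/d)^{1/2})$. Radial derivatives at $r\approx L$ give a term of size $(\lambda/L)(\lambda L)^{-1/2}e^{-\veps L/2}\mathfrak a(\omega)$, which accounts for the rest of \eqref{comm}.
\end{proof}

\subsection{The resolvent kernel}

The planar Green function is $\cG_z(D)=\frac i4H_0^{(1)}(zD)$, where $D$ is the distance. The standard bounds for Hankel functions give, for all $D>0$,
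\begin{equation}\label{green}
|\cG_z(D)|\lesssim(\lambda D)^{-1/2}e^{-\veps D},\qquad|\cG_z(D)-\cG_{\lambda+i}(D)|\lesssim\lambda^{-1/2}.
\end{equation}
For the second bound with $D\le1$, use $|\partial_z\cG_z|=\frac14D|H_1^{(1)}(zD)|\lesssim\lambda^{-1/2}$. By \eqref{mixture}, the Green function of a flat cone is $\int\cG_z(D)\,dm_{x,y}(D)$. It therefore also satisfies \eqref{green}, with $D=\dist(x,y)$.

\begin{lemma}\label{lem:kernel}
There is an absolute constant $\kappa_0>0$ such that
\[
\|R(\lambda+i\veps)-R(\lambda+i)\|_{L^1\to L^\infty}\lesssim\lambda^{-1/20},\qquad\lambda^{-\kappa_0}\le\veps\le1.
\]
\end{lemma}

\begin{proof}
Let $a$ be the exponent of Theorem \ref{thm:count} for $\gamma=1/100$. Put $\kappa_0=10^{-3}/(a+2)$ and $L=2\lambda^{2\kappa_0}$. Fix $x\in X\setminus\Sigma$. We choose a center $p$, and let $W_z$ be the Green function of $C_p$ with pole at $x$.

If $\dist(x,\Sigma)\ge\lambda^{-1/5}$, take
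\[
p=x,\qquad d=\lambda^{-1/5},\qquad A=1,\qquad\vartheta=\lambda^{-2/5}.
\]
Otherwise let $p$ be the nearby cone point, and take
\[
d=1,\qquad A=\lambda^{4/5},\qquad\vartheta=\lambda^{-1/5}.
\]
In both cases \eqref{Whyp} holds with $\mathfrak a=1$. The bounds on $W_z$ and $\partial_rW_z$ follow from \eqref{green} and the interior gradient estimate at scale $1/\lambda$. In the first case $\partial_\omega W_z=0$. In the second, rotation invariance lets us move $\partial_\omega$ onto the pole $x$. The gradient estimate in $x$, on a disk of radius $\min(r_x/2,1/\lambda)$, shows that this derivative costs a factor $O(1+\lambda r_x)=O(A)$.

In both cases $\vartheta^{-2}+A\vartheta^{-1}\lesssim\lambda d$ and $\vartheta/d=\lambda^{-1/5}$. By Theorem \ref{thm:count} we may take $N$ with $NL^2\lesssim\lambda^{1/100}$. The function $\chi$ of Lemma \ref{lem:cut} is supported in $\cU_p$. So $(\chi W_z)^\sharp$ differs from a localized Green function of the chart at $p$ by a smooth function vanishing near $\Sigma$, and
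\[
(\Delta-z^2)(\chi W_z)^\sharp=\delta_x+E_z,\qquad E_z=([\Delta,\chi]W_z)^\sharp .
\]
Hence the resolvent kernel is $R(z)(x,\cdot)=(\chi W_z)^\sharp-R(z)E_z$. Since $\veps L\ge\lambda^{\kappa_0}$, the last term in \eqref{comm} is negligible, and \eqref{res1} gives
\[
\|R(z)E_z\|_\infty\lesssim T\lambda^{-1/2}\cdot(NL^2)^{1/2}\lambda^{1/2}N^{1/2}\lambda^{-1/10}\lesssim\lambda^{-1/20}.
\]
The same holds at $\lambda+i$, with the same $\chi$. Finally, \eqref{green} gives
\[
\|(\chi W_z-\chi W_{\lambda+i})^\sharp\|_\infty\lesssim NL^2\lambda^{-1/2}\lesssim\lambda^{-1/20}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{main}]
Take $\kappa=\kappa_0$, and note that $\kappa\le1/20$. The resolvent kernel is symmetric, so the kernel of $Q_\veps$ is its imaginary part. Thus $Q_\veps-Q_1$ has norm $O(\lambda^{-1/20})$ from $L^1$ to $L^\infty$. By \eqref{res1}, it has norm $O(T\lambda^{-2/3})$ from $L^{6/5}$ to $L^6$. Interpolating, for $T\le\lambda^{\kappa(1-6/q)}$ we find
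\[
\|Q_\veps-Q_1\|_{q'\to q}\lesssim T^{6/q}\lambda^{-4/q}\lambda^{-\frac1{20}(1-\frac6q)}\le\lambda^{-4/q}=\lambda^{2\delta(q)-1}.
\]
By \eqref{res1}, $Q_1$ obeys the same bound, and hence so does $Q_\veps$. Now \eqref{window} and duality give \eqref{main}. The multiplicity bound follows from the case $q=\infty$ by integrating $\sum|\phi_j(x)|^2$ over the surface.
\end{proof}

\section{Thin cluster estimates for $2<q\le6$}

\subsection{Small balls and beams}

We begin with a nonconcentration estimate. For related results on domains with corners, see \cite{CTo}. Fix an even Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\supp\widehat\psi\subset[-1,1]$.

\begin{lemma}\label{lem:ball}
If $u=\Pi_{k,1}u$ with $k\ge0$, and $B$ is a ball of radius $r$, then $\|u\|_{L^2(B)}\lesssim r^{1/2}\|u\|_2$. Dually, $\|f\|_*\lesssim r^{1/2}\|f\|_2$ whenever $\supp f\subset B$.
\end{lemma}

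\begin{proof}
Weber's integral \cite[\S13.31]{Wa} and the inequality $I_\nu\le I_0$ give, uniformly in $\nu\ge0$,
\[
\int_0^RJ_\nu(t)^2t\,dt\le e\int_0^\infty e^{-t^2/R^2}J_\nu(t)^2t\,dt=\tfrac e2R^2e^{-R^2/2}I_\nu(R^2/2)\lesssim R.
\]
On a flat cone, $F(P)$ acts on each angular mode as a Hankel multiplier. Taking Hilbert--Schmidt norms mode by mode, we get $\|\mathbf 1_BF(P)\|_{2\to2}^2\lesssim r\int_0^\infty|F|^2$ when $B$ is centered at the tip.

For $d\le1$, let $F(\tau)=\psi(d(\tau-k))+\psi(d(\tau+k))$. Then $u=F(P)u_d$, where $u_d=\Pi_{k,1}u_d$ and $\|u_d\|_2\le\|u\|_2$. If $r\le d$ and $B(x,2d)$ is a conic ball with tip $x$, finite propagation speed yields
\[
\|u\|_{L^2(B(x,r))}\lesssim(r/d)^{1/2}\|u_d\|_{L^2(B(x,2d))}.
\]
With $d=1$, this proves the lemma for balls centered on $\Sigma$, and hence whenever $\min(1,\dist(x,\Sigma))\lesssim r$. Otherwise, let $d$ be a small multiple of $\min(1,\dist(x,\Sigma))$ and regard $x$ as the tip of the plane. Then apply the case already proved to $u_d$ on $B(x,2d)$.
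\end{proof}

Call $B(p,r)$ \emph{regular} if $r\le1/100$ and $B(p,20r)$ is an embedded Euclidean disk disjoint from $\Sigma$. If also $\lambda r\ge1$, put $\theta=(\lambda r)^{-1/2}$. A \emph{beam} on this disk is a function
\[
g(s,y)=\frac{e^{i\lambda s}}{r^2\theta}\,G_0\Big(\frac sr,\frac y{r\theta}\Big),\qquad G_0\in C_c^\infty((-1,1)^2),\quad\|G_0\|_{C^{200}}\le1,
\]
where $(s,y)$ are Euclidean coordinates centered at $p$. We have $\|g\|_1\lesssim1$, and Lemma \ref{lem:ball} gives $\|g\|_*\lesssim(\lambda\theta)^{1/2}$. Thin windows improve on this bound.

\begin{lemma}\label{lem:beam}
For every small $\eta>0$ there are $T_\eta$ and $\lambda_\eta$ such that all beams with $\lambda\ge\lambda_\eta$ satisfy
\[
\|\Pi_{\lambda,1/T_\eta}g\|_2\lesssim\eta(\lambda\theta)^{1/2}.
\]
Under \eqref{dioph}, both $T_\eta$ and $\lambda_\eta$ can be taken to be powers of $1/\eta$.
\end{lemma}

The proof occupies \S\S\ref{sec:short}--\ref{sec:diff}. We may replace $g$ by $\bar g$, which is a beam in the opposite direction. By \eqref{window}, it suffices to show that
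\begin{equation}\label{goal}
\langle Q_{1/T}g,g\rangle\lesssim\eta^2T\theta
\end{equation}
for one of three values of $T$, depending only on $\eta$. We then let $T_\eta$ be the largest of them.

Each parameter below, including $\lambda_\eta$, is bounded by a fixed power of the earlier parameters and of the values of $M$ and $1/\zeta$ at earlier parameters. This gives the last assertion of the lemma, because $M(L)\lesssim L^2/\zeta(L)$. To see this inequality, note that the directions in $B_p(L)$ correspond to preimages of $p$ under the maps $\exp_c$, $c\in\Sigma$. Each set $\cU_c\cap\{r\le L\}$ is a union of $O(1/\zeta(L))$ convex sets, and \eqref{mult} applies to each of them.

\subsection{The case of short beams}\label{sec:short}

Take
\[
T=\eta^{-2},\qquad L=T^2,\qquad M=M(L),\qquad r_*=(TML^2)^{-4}.
\]
If $\theta\ge\lambda^{-1/20}$, then Lemma \ref{lem:kernel} and \eqref{res2} give $\langle Q_\veps g,g\rangle\lesssim\lambda^{-1/20}+\theta\lesssim\theta$, which is \eqref{goal}.

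Suppose next that $\theta\le\lambda^{-1/20}$ and $r\le r_*$. Work on $C_p=\RR^2$, with polar angle $\omega\in[-\pi,\pi]$ measured from the $s$-axis. After reversing the beam if necessary, the at most one direction in $B_p(1)$ has $|\omega|\ge\pi/2$. Let $W_0=\cG_z*g$. By \eqref{green}, $|W_0|\lesssim\theta$ everywhere. For $|x|\ge4r$ we claim that
\begin{equation}\label{W0}
|W_0|+\lambda^{-1}|\nabla W_0|+\theta|\partial_\omega W_0|\lesssim(\lambda|x|)^{-1/2}e^{-\veps|x|}\mathfrak a(\omega),\qquad\mathfrak a=(1+|\omega|/\theta)^{-200}.
\end{equation}
The functions $\lambda^{-1}\nabla g$ and $\theta\partial_\omega g$ have the same form as $g$, so it is enough to treat $W_0$. When $|\omega|\lesssim\theta$, use \eqref{green}. Otherwise the convolution integral has phase $\lambda(s'+|x-x'|)$. Its $s'$-derivative is comparable to $\lambda\omega^2$, and its $k$th $s'$-derivative is $O(\lambda\omega^2|x|^{1-k})$. Each integration by parts in $s'$ therefore gains $(\lambda r\omega^2)^{-1}=(\theta/\omega)^2$. This proves \eqref{W0}.

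Let $\chi_1=\beta(|x|/10r)+(1-\beta(|x|/10r))\beta(|\omega|)$. By \eqref{W0}, $[\Delta,\chi_1]W_0=O(\lambda^{-8})$. Apply Lemma \ref{lem:cut} to $\chi_1W_0$ with $d=1$, $A=1/\theta$, $\vartheta=\lambda^{-1/2}$ and $N=M$. The function $\chi\chi_1W_0$ is supported in $\cU_p$, and its push-forward $v$ satisfies $(\Delta-z^2)v=g+E$. Since $\vartheta=\theta r^{1/2}$ and $\|\mathfrak a\|_2\lesssim\theta^{1/2}$,
\[
\|E\|_2\lesssim ML(\lambda\theta)^{1/2}(r^{1/4}+e^{-T/2}).
\]
Separating the preimages with $|x|\le1$ from the others, we also have $|v|\lesssim\theta+ML^2\lambda^{-1/2}$. Now write $\langle R(z)g,g\rangle=\langle v,g\rangle-\langle E,R(\bar z)g\rangle$. Then \eqref{res2} gives
\[
|\langle R(z)g,g\rangle|\lesssim\theta\big(1+ML^2r^{1/2}+TML(r^{1/4}+e^{-T/2})\big)\lesssim\theta,
\]
by the choice of $r_*$ and \eqref{quasi}. This is again \eqref{goal}.

\subsection{The case of long beams which avoid the cone points}

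From now on $r\ge r_*$. Put $h=\lambda^{-1/2}$, $y=hY$ and $D_Y=-i\partial_Y$. Until the end of \S\ref{sec:diff}, norms and inner products on $X$ use the area measure divided by $h$, which is locally $ds\,dY$. Write
\[
g_1=hg=e^{i\lambda s}G(s,Y),\qquad\cL=\frac i{2\lambda}(\Delta-z^2),
\]
so that $\|G\|_{C^8}\le r_*^{-C}$. Since $h\le\theta$, \eqref{goal} follows from
\begin{equation}\label{goal2}
|\langle\cL^{-1}g_1,g_1\rangle|\lesssim\eta^2T .
\end{equation}
By \eqref{res2}, if $\cL v=g_1+E$ then
\begin{equation}\label{approx}
|\langle\cL^{-1}g_1,g_1\rangle|\lesssim|\langle v,g_1\rangle|+T\|E\|_*\|g_1\|_2 .
\end{equation}
We construct $v$ using the identity
\begin{equation}\label{parax}
\cL(e^{izs}\Phi)=e^{izs}\Big[\big(\partial_s+\tfrac i2D_Y^2\big)\Phi+\tfrac i{2\lambda}(2\veps\partial_s-\partial_s^2)\Phi\Big].
\end{equation}
The solution of $(\partial_s+\frac i2D_Y^2)\Phi^0=e^{\veps s}G$ which vanishes behind the beam is
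\begin{equation}\label{Phi0}
\Phi^0(s)=\int_{-\infty}^se^{-i(s-s')D_Y^2/2}e^{\veps s'}G(s',\cdot)\,ds'.
\end{equation}

Take $T=T_1=(\eta r_*)^{-C_1}$, $L_1=T_1^2$ and $\sigma_1=T_1^{C_1}$, with $C_1$ a large constant. Suppose that, for $g$ or for $\bar g$, the rectangle $\{-r\le s\le L_1,\ |Y|\le\sigma_1\}$ develops into $X\setminus\Sigma$. Let
\[
v=\big(\beta(s/L_1)\,\beta(|Y|/\sigma_1)\,e^{izs}\Phi^0\big)^\sharp .
\]
The $L^2_Y$ norms of $\Phi^0$ and its derivatives up to order two are $O(r_*^{-C})$. By \eqref{parax} and \eqref{mult},
\[
\|E\|_2\lesssim(L_1/r_*)^C(\sigma_1^{-1}+\lambda^{-1}+e^{-T_1/2}).
\]
The dispersive estimate gives $|\Phi^0|\lesssim r_*^{-C}(1+|s|)^{-1/2}$, and each piece of the rectangle of unit length has bounded multiplicity. Hence
\[
|v|\lesssim r_*^{-C}\sum_{k\ge1}k^{-1/2}e^{-k/T_1}\lesssim r_*^{-C}T_1^{1/2}.
\]
Now \eqref{approx} implies \eqref{goal2}.

\subsection{The diffractive case}\label{sec:diff}

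It remains to treat beams for which both rectangles are obstructed. Slide the cross-section $|Y|\le\sigma_1$ in each direction until it first meets $\Sigma$. The two cone points found in this way are joined by a saddle connection $e_0$. It has length $|e_0|\le3L_1$ and makes an angle $O(\sigma_1h)$ with the beam.

Change coordinates so that $e_0$ is the segment $0\le s\le|e_0|$, $Y=0$. This alters the phase $\lambda s$ by an affine function of $(s,Y)$ with gradient $O(\sigma_1^2)$. So, with $\sigma$ a suitable power of $\sigma_1$, we again have $g_1=e^{i\lambda s}G$, where now
\[
\|G\|_{C^8}\le\sigma,\qquad|e_0|\le\sigma,\qquad\supp G\subset\{\sigma^{-1}\le s\le|e_0|-\sigma^{-1},\ |Y|\le\sigma\}.
\]
Take $T=(\sigma/\eta)^{C_2}$ with $C_2$ large, and put $L=T^2$ and $\Lambda=TM(L)$. The exponents $C$ below do not depend on $C_2$.

\subsubsection{Lanes}

Let $e$ be a directed saddle connection of length at most $L$. Let $e^+$ and $e^-$ be the rays from its endpoint which make the angle $\pi$ with $e$, measured on the left and on the right respectively. Stop each ray at its first cone point, or at length $L$ if that comes first. In the latter case call it \emph{terminal}. A \emph{lane} is a directed saddle connection of length at most $L$ or a terminal segment. There are $O(M(L))$ lanes. Each carries coordinates $(s,Y)$, with $Y>0$ on its left.

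Put $\zeta=\frac1{10}\min(\zeta(2L),\sigma^{-1})$. By the definition of $\zeta(2L)$, no saddle connection of length at most $2L$ leaves the initial point of a lane at an angle $0<|\varphi|<\zeta(2L)$ from that lane. Therefore the strip $\{0\le s\le|e|,\ |y|\le2\zeta\}$ about any lane $e$ develops into $X$ and contains no cone point other than the endpoints of $e$.

We also need to know how lanes return to the beam. Suppose that a lane $e$ passes within $\zeta/4$ of the support of $g_1$, at an angle at most $\zeta/2L$ from $e_0$. Followed backwards, it stays in the strip about $e_0$ and comes within distance $\zeta$ of the initial point $c$ of $e_0$. Since the strip about $e$ contains no further cone points, $e$ must start at $c$. Its angle with $e_0$ is then zero, so this passage is $e_0$ itself. The same argument applies to the reversed lane $\bar e_0$. Thus, for large $\lambda$,
\begin{equation}\label{transverse}
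\text{every other such passage crosses the line of $e_0$ at an angle at least $\zeta/2L$.}
\end{equation}

\subsubsection{The model problem}

On $\mathcal H=\bigoplus_eL^2(\RR_Y)$, with one summand for each lane, let
\[
S=\bigoplus_ee^{iz|e|}e^{-i|e|D_Y^2/2},\qquad\|S\|\le e^{-10\veps}.
\]
Let $J$ be the operator which, for each nonterminal lane $e$, transfers the part $Y>0$ of the $e$-component to the lane $e^+$ and the part $Y<0$ to the lane $e^-$. It annihilates the terminal components. The maps $e\mapsto e^\pm$ are injective, so $\|J\|\le1$. With $\Phi^0$ as in \eqref{Phi0}, let $f\in\mathcal H$ have the single component $f_{e_0}=e^{iz|e_0|}\Phi^0(|e_0|)$. Define $F\in\mathcal H$ by
\[
F=J(f+SF).
\]
The trivial bound is $\|F\|\lesssim\sigma^CT$. The next lemma expresses the dispersion of the beam.

\begin{lemma}\label{lem:model}
For every lane $e$ and every $\tau\ge\sigma^{-1}$,
\[
\|e^{-i\tau D_Y^2/2}F_e\|_{L^\infty(|Y|\le\sigma)}\lesssim\sigma^CT^{3/4}.
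\]
\end{lemma}

\begin{proof}
For real $t$, the unitary dilation $\cD_tu(Y)=e^{t/2}u(e^tY)$ commutes with $J$, and
\[
S_t:=\cD_tS\cD_t^{-1}=\bigoplus_ee^{iz|e|}\exp\big(-\tfrac i2|e|e^{-2t}D_Y^2\big).
\]
This family is holomorphic in $0<\Im t<\pi/4$, is strongly continuous up to the real axis, and has norm at most $e^{-10\veps}$.

If $u\in C_c^\infty([-\sigma,\sigma])$ and $\tau\ge\sigma^{-1}$, then $\cD_te^{-i\tau D_Y^2/2}u$ has Fourier transform
\[
e^{-t/2}\exp\big(-\tfrac i2\tau e^{-2t}\xi^2\big)\,\widehat u(e^{-t}\xi).
\]
Since $|\widehat u(\xi)|\le C_u(1+|\xi|)^{-1}e^{\sigma|\Im\xi|}$ for complex $\xi$, this extends in the same way with values in $L^2$. At $t=i\alpha$, where $\alpha=\sigma^{-3}$, its modulus is at most
\begin{equation}\label{gauss}
\|u\|_1\exp\big(-\tfrac12\tau\sin(2\alpha)\xi^2+\sigma\alpha|\xi|\big)\lesssim\|u\|_1\,e^{-\xi^2/4\sigma^4}.
\end{equation}
By \eqref{Phi0}, $f_t=\cD_tf$ therefore extends as well, and $\|f_{i\alpha}\|\lesssim\sigma^C$. Put $F_t=(1-JS_t)^{-1}Jf_t$. The function $t\mapsto\langle F_{t,e},\cD_{\bar t}e^{i\tau D_Y^2/2}u\rangle$ is holomorphic in the strip, continuous up to the real axis, and constant there. Hence it is constant. Evaluating at $t=i\alpha$ and using the complex conjugate of \eqref{gauss}, we get
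\begin{equation}\label{pair}
|\langle e^{-i\tau D_Y^2/2}F_e,u\rangle|\lesssim\|u\|_1\int e^{-\xi^2/4\sigma^4}|\widehat{F_{i\alpha,e}}(\xi)|\,d\xi .
\end{equation}

At $t=i\alpha$ we have $\|F_t\|\lesssim\sigma^CT$ and $\|F_t\|\le\|f_t+S_tF_t\|$. So $\|F_t\|^2-\|S_tF_t\|^2\lesssim\sigma^CT$, and consequently
\[
\int\min(1,\veps+\alpha\xi^2)\,|\widehat{F_{i\alpha,e}}(\xi)|^2\,d\xi\lesssim\sigma^CT.
\]
Since $\int(\veps+\alpha\xi^2)^{-1}d\xi=\pi(T/\alpha)^{1/2}$, the Cauchy--Schwarz inequality bounds the integral in \eqref{pair} by $\sigma^CT^{3/4}$.
\end{proof}

\subsubsection{The parametrix}

We now remove the part of the wave which comes very close to a cone point. For small $b>0$, let $\chi_b=1-\beta(|Y|/b)$ and define $F^b$ by $F^b=J\chi_b(f+SF^b)$. Then
\[
F-F^b=J(1-\chi_b)(f+SF)+J\chi_bS(F-F^b).
\]
By Lemma \ref{lem:model}, $f+SF$ is $O(\Lambda^C)$ on $|Y|\le1$. Hence
\begin{equation}\label{removed}
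\|F-F^b\|+\|(1-\chi_b)(f+SF^b)\|\lesssim\Lambda^Cb^{1/2}.
\end{equation}
On functions vanishing near $Y=0$, the operator $J$ commutes with $D_Y$. So, for $k\le4$,
\[
\|D_Y^kF^b\|\le\|D_Y^kf\|+e^{-10\veps}\|D_Y^kF^b\|+C\sum_{j<k}b^{j-k}\|D_Y^j(f+SF^b)\|.
\]
Induction on $k$, carried out first for the partial sums of the Neumann series, gives
\begin{equation}\label{derivs}
\|D_Y^kF^b\|\lesssim\Lambda^Cb^{-k},\qquad k\le4 .
\end{equation}

On the lane $e$, put $\Phi_e(s)=e^{-isD_Y^2/2}F^b_e$, adding $\Phi^0(s)$ if $e=e_0$. Thus $e^{iz|e|}\Phi_e(|e|)=(f+SF^b)_e$. We freeze this profile near the ends of the lane. For small $\ell>0$, let $\beta_0=\beta(s/\ell)$, $\beta_1=\beta((|e|-s)/\ell)$ and
\[
\widetilde\Phi_e(s)=\beta_0\Phi_e(0)+\beta_1\chi_b\Phi_e(|e|)+(1-\beta_0-\beta_1)\Phi_e(s).
\]
If $e$ is terminal, multiply this by $\beta(s/L)$. Finally, push forward from each strip and sum:
\[
v=\sum_e\big(\beta(\ell|Y|)\,e^{izs}\widetilde\Phi_e\big)^\sharp .
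\]
For large $\lambda$, the terms are supported in the strips constructed above. Near the ends of the lanes, the profiles are independent of $s$ and vanish near $Y=0$. The half-strips on the left and right of $e$ continue into those of $e^+$ and $e^-$, and the equation for $F^b$ says that the terms agree there. So $v\in H^2$, and $v$ vanishes near $\Sigma$.

We estimate $E=\cL v-g_1$ by \eqref{parax}, \eqref{derivs} and \eqref{mult}. Apart from the source term and the terminal cutoff, $(\partial_s+\frac i2D_Y^2)\widetilde\Phi_e$ equals
\begin{multline*}
-\beta_1'(1-\chi_b)\Phi_e(|e|)+\beta_0'\big(\Phi_e(0)-\Phi_e(s)\big)+\beta_1'\big(\Phi_e(|e|)-\Phi_e(s)\big)\\
+\tfrac i2D_Y^2\big(\beta_0\Phi_e(0)+\beta_1\chi_b\Phi_e(|e|)\big).
\end{multline*}
By \eqref{removed}, the first term, multiplied by $e^{izs}$, has $L^2$ norm $O(\Lambda^C\ell^{-1/2}b^{1/2})$. It is supported in a ball of radius $2\ell$, so Lemma \ref{lem:ball} shows that its $\|\cdot\|_*$ norm is $O(\Lambda^Cb^{1/2})$. The other terms are $O(\Lambda^Cb^{-2})$ in $L^2_Y$, and they are supported on $s$-intervals of length $\ell$. The transverse cutoff contributes $O(\Lambda^Cb^{-1}\ell)$, and the terminal cutoff contributes $O(\Lambda^Ce^{-T/2})$. The last term of \eqref{parax} contributes $O(\Lambda^Cb^{-4}\ell^{-2}\lambda^{-1})$. Altogether,
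\[
\|E\|_*\lesssim\Lambda^C\big(b^{1/2}+e^{-T/2}+b^{-2}\ell^{1/2}+b^{-4}\ell^{-2}\lambda^{-1}\big).
\]
Choose first $b$ and then $\ell$ as large negative powers of $\Lambda$, and take $\lambda$ large. By \eqref{quasi}, we obtain $T\|E\|_*\|g_1\|_2\lesssim1$.

It remains to bound $\langle v,g_1\rangle$. By Lemma \ref{lem:model} and \eqref{removed}, the passages of $e_0$ and $\bar e_0$ along the beam contribute $O(\sigma^CT^{3/4})$. There are $O(\Lambda^C)$ other passages. On each of them the profile is $O(\Lambda^C)$, by \eqref{derivs} and the choice of $b$. By \eqref{transverse}, each meets $\supp G$ in a set whose $s$-extent is $O(hL/(\ell\zeta))$. Their total contribution is $O(\Lambda^Ch/\zeta)$, which is $O(1)$ for large $\lambda$. Hence \eqref{approx} gives
\[
|\langle\cL^{-1}g_1,g_1\rangle|\lesssim\sigma^CT^{3/4}\le\eta^2T,
\]
provided $C_2$ is large enough. This proves \eqref{goal2}, and with it Lemma \ref{lem:beam}.\qed

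\subsection{From beams to $L^q$}\label{sec:end}

Let $u=\Pi_{\lambda,1/T_\eta}u$, with $\|u\|_2=1$ and $\lambda\ge\lambda_\eta$. Since $T_\eta\ge\eta^{-2}$, by \eqref{main} we may also assume $\|u\|_\infty\lesssim\eta\lambda^{1/2}$.

\begin{lemma}\label{lem:L4}
There is an absolute constant $c>0$ such that, with $\eta_1=\eta^c$, every ball $B$ of radius $r\le4$ satisfies $\|u\|_{L^4(B)}\lesssim\eta_1(\lambda r)^{1/8}$.
\end{lemma}

\begin{proof}
Up to a point, any ball is covered by disks whose $10$-fold dilates are regular, with $O(1)$ disks of each radius $2^{-j}r$. It therefore suffices to treat such a disk $B$. Put $\mu=\lambda r$ and $K=\eta^{-c'}$, with $c'>0$ small. If $\mu\le K^8$, the $L^\infty$ bound gives $\|u\|_{L^4(B)}\lesssim\eta K^3\mu^{1/8}$, which suffices. So assume $\mu\ge K^8$. We use the bilinear argument of Fefferman and C\'ordoba.

Let $\chi_B$ be a cutoff equal to $1$ on $B$ and supported in $2B$. Set $v(x)=r^{1/2}(\chi_Bu)(rx)$ on $\RR^2$, so that $\|v\|_4=\|\chi_Bu\|_4$. Lemma \ref{lem:ball} and Caccioppoli's inequality give $\|v\|_2\lesssim1$ and $\|(\Delta-\mu^2)v\|_2\lesssim\mu$. Let $v_0$ have Fourier transform $\beta(||\xi|-\mu|/K)\,\widehat v$. The Euclidean version of \eqref{unit}, summed over unit annuli by Cauchy--Schwarz, gives
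\[
\|v-v_0\|_4\lesssim K^{-1/2}\mu^{1/8}.
\]

Write $v_0=\sum v_j$, using a smooth partition of the frequency plane into sectors of angle $K^3\theta$, where $\theta=\mu^{-1/2}$. By the triangle inequality, we may keep only the sectors within a fixed angle $\pi/4$. In suitable coordinates, $v_j$ is the convolution of $v$ with $e^{i\mu s}\mu^{1/2}k_j(s,\mu^{1/2}y)$, where each Schwartz seminorm of $k_j$ is bounded by a power of $K$. Cut this kernel into strips of width $\mu^{-1/2}$. We see that $r^{-1/2}v_j(x)$ is the pairing of $u$ with a combination of beams whose coefficients have absolute sum $O(K^C)$. By Lemma \ref{lem:beam},
\[
\|v_j\|_\infty\lesssim K^C\eta\,\mu^{1/4}.
\]
The products $v_jv_{j'}$ from neighboring sectors have boundedly overlapping Fourier supports. Hence the squared $L^2$ norm of their sum is $O(K^C\eta^2\mu^{1/2})$.

In the remaining products, the two frequencies $\xi'$ and $\xi-\xi'$ make an angle $\gtrsim K^3\theta$. For fixed $\xi\neq0$, the map $\xi'\mapsto(|\xi'|,|\xi-\xi'|)$ is at most two-to-one, and its Jacobian is the sine of this angle. So the relevant $\xi'$ have measure $O(K^2/(K^3\theta))$. By Cauchy--Schwarz and Plancherel, the squared $L^2$ norm of the sum of these products is $O(\mu^{1/2}/K)$. In total, $\|v\|_4\lesssim(K^{-1/4}+K^C\eta^{1/2})\mu^{1/8}$, and the lemma follows.
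\end{proof}

\begin{proof}[Proof of \eqref{littleo} and \eqref{lowpower}]
As in \cite{So17}, we combine a weak type estimate with the Lorentz space argument of Bak and Seeger \cite{BaS}. Let $\cK=\psi(P-\lambda)+\psi(P+\lambda)$, so that $\cK\ge\Pi_{\lambda,1}$. Decompose $\widehat\psi$ into smooth even pieces supported in $|t|\approx r$, for dyadic $\lambda^{-1}\lesssim r\le1$, with the smallest piece supported in $|t|\lesssim\lambda^{-1}$. This gives $\cK=\sum_r\cK_r$, where the multiplier of $\cK_r$ is $O(r(1+r|\tau-\lambda|)^{-10})$. We have
\[
\|\cK_r\|_{2\to2}\lesssim r,\qquad\|\cK_r\|_{2\to6}\lesssim r^{1/2}\lambda^{1/6},\qquad|\cK_r(x,y)|\lesssim(\lambda/r)^{1/2}\mathbf 1_{\dist(x,y)\le2r}.
\]
The second bound follows from \eqref{unit}. The third is the standard stationary phase bound in the plane. It passes to cones by \eqref{mixture}, and to $X$ by finite propagation speed.

If $|f|\le\mathbf 1_E$ and $|f'|\le\mathbf 1_{E'}$, then
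\begin{align*}
|\langle\cK f,f'\rangle|&\lesssim\sum_r\min\big((\lambda/r)^{1/2}|E||E'|,\ r^{1/2}\lambda^{1/6}|E|^{1/2}|E'|^{5/6}\big)\\
&\lesssim\lambda^{1/3}(|E||E'|)^{5/6}(|E'|/|E|)^{1/12},
\end{align*}
and the same holds with $E$ and $E'$ interchanged. Decompose a general $f$ dyadically according to its decreasing rearrangement. Schur's test then gives $\langle\cK f,f\rangle\lesssim\lambda^{1/3}\|f\|_{L^{6/5,2}}^2$. By duality, $\|u\|_{L^{6,2}}\lesssim\lambda^{1/6}$.

Next let $E=\{|u|>\alpha\}$ and $f=\mathbf 1_Eu/|u|$. Then $\alpha^2|E|^2\le\langle\cK f,f\rangle$. Lemma \ref{lem:L4} gives $|E\cap B(x,2r)|\lesssim\alpha^{-4}\eta_1^4(\lambda r)^{1/2}$. Hence
\[
\alpha^2|E|\lesssim\sum_r\min\big(r,\ (\lambda/r)^{1/2}|E|,\ \lambda\alpha^{-4}\eta_1^4\big)\lesssim\big(\lambda^{1/3}|E|^{2/3}\big)^{1/2}\big(\lambda\alpha^{-4}\eta_1^4\big)^{1/2}.
\]
That is, $\|u\|_{L^{6,\infty}}\lesssim\eta_1^{1/2}\lambda^{1/6}$. It follows that
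\[
\|u\|_6\lesssim\|u\|_{L^{6,2}}^{1/3}\|u\|_{L^{6,\infty}}^{2/3}\lesssim\eta_1^{1/3}\lambda^{1/6}.
\]
Interpolation with $L^2$ gives $\|u\|_q\lesssim\eta_1^{1/2-1/q}\lambda^{\delta(q)}$ for $2<q\le6$. Since $\eta$ is arbitrary, \eqref{littleo} follows. Under \eqref{dioph}, we may take $\eta$ to be a small power of $\veps+\lambda^{-1}$, which gives \eqref{lowpower}. This completes the proof of Theorem \ref{thm:X}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
It remains to check \eqref{dioph} on the double of a rational polygon with algebraic vertices. Let $\Gamma$ be the finite group generated by the linear parts of the reflections in the sides. Unfold two saddle connections of length at most $L$ which issue from one vertex at an angle $|\varphi|\le2\pi$. Each passes through $O(L)$ copies of $\Omega$, and consecutive copies share a vertex. So they become vectors $V$ and $V'$, each a sum of $O(L)$ vectors of the form $A(x-x')$, with $A\in\Gamma$ and $x,x'$ vertices of $\Omega$. Then $\det(V,V')$ lies in a fixed number field, has bounded denominator, and has all its conjugates $O(L^2)$. Taking the norm, we see that it is either zero or at least $cL^{-C}$ in modulus. Since $|\det(V,V')|=|V||V'||\sin\varphi|$, \eqref{dioph} follows.
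\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} J. Aguilar and J.-M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. \textbf{22} (1971), 269--279.

\bibitem{BaS} J.-G. Bak and A. Seeger, \emph{Extensions of the Stein--Tomas theorem}, Math. Res. Lett. \textbf{18} (2011), 767--781.

\bibitem{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977), 249--276.

\bibitem{BFM} M. D. Blair, G. A. Ford and J. L. Marzuola, \emph{$L^p$-bounds on spectral clusters associated to polygonal domains}, Rev. Mat. Iberoam. \textbf{34} (2018), 1071--1091; arXiv:1504.00079.

\bibitem{BS} M. D. Blair and C. D. Sogge, \emph{Logarithmic improvements in $L^p$ bounds for eigenfunctions at the critical exponent in the presence of nonpositive curvature}, Invent. Math. \textbf{217} (2019), 703--748.

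\bibitem{CG} Y. Canzani and J. Galkowski, \emph{Growth of high $L^p$ norms for eigenfunctions: an application of geodesic beams}, Anal. PDE \textbf{16} (2023), 2267--2325.

\bibitem{Ch} A. Chabert, \emph{$L^4$ norm of spectral projectors on polynomially small frequency intervals for $S^1$-symmetric surfaces}, arXiv:2605.30679.

\bibitem{CT} J. Cheeger and M. Taylor, \emph{On the diffraction of waves by conical singularities I, II}, Comm. Pure Appl. Math. \textbf{35} (1982), 275--331 and 487--529.

\bibitem{CTo} H. Christianson and J. A. Toth, \emph{Small-scale mass estimates for Neumann eigenfunctions: piecewise smooth planar domains}, arXiv:2309.10875.

\bibitem{FHH} G. A. Ford, A. Hassell and L. Hillairet, \emph{Wave propagation on Euclidean surfaces with conical singularities I: Geometric diffraction}, J. Spectr. Theory \textbf{8} (2018), 605--667.

\bibitem{GM} P. Germain and S. L. Rydin Myerson, \emph{Bounds for spectral projectors on tori}, Forum Math. Sigma \textbf{10} (2022), e24.

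\bibitem{GT} E. Gutkin and S. Troubetzkoy, \emph{Directional flows and strong recurrence for polygonal billiards}, International Conference on Dynamical Systems (Montevideo, 1995), Longman, 1996.

\bibitem{HT} A. Hassell and M. Tacy, \emph{Improvement of eigenfunction estimates on manifolds of nonpositive curvature}, Forum Math. \textbf{27} (2015), 1435--1451.

\bibitem{HS} X. Huang and C. D. Sogge, \emph{Curvature and sharp growth rates of log-quasimodes on compact manifolds}, Invent. Math. \textbf{239} (2025), 947--1008.

\bibitem{Ka} A. Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. \textbf{111} (1987), 151--160.

\bibitem{KNT} T. Krueger, A. Nogueira and S. Troubetzkoy, \emph{On the complexity of polygonal billiards}, arXiv:2312.04133.

\bibitem{Ma} H. Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 151--176.

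\bibitem{Sc} D. Scheglov, \emph{Complexity growth of a typical triangular billiard is weakly exponential}, arXiv:1208.4679.

\bibitem{So88} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. \textbf{77} (1988), 123--138.

\bibitem{So11} C. D. Sogge, \emph{Kakeya--Nikodym averages and $L^p$-norms of eigenfunctions}, Tohoku Math. J. \textbf{63} (2011), 519--538.

\bibitem{So17} C. D. Sogge, \emph{Improved critical eigenfunction estimates on manifolds of nonpositive curvature}, Math. Res. Lett. \textbf{24} (2017), 549--570.

\bibitem{SZ} C. D. Sogge and S. Zelditch, \emph{Riemannian manifolds with maximal eigenfunction growth}, Duke Math. J. \textbf{114} (2002), 387--437.

\bibitem{Wa} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Zh} C. Zhang, \emph{Sharp logarithmic improvements for spectral projections}, arXiv:2612.01971.

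\end{thebibliography}

\end{document}
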